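\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{para}[equation]{}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Cart}{Cart}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\st}{\mathrm{st}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Art}{\mathrm{Art}}
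\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\W}{\widehat W}

\begin{document}

\title{Derived Cartier theory and the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Cartier's classification of commutative formal groups to derived algebraic geometry. For every animated $\Zp$-algebra $R$ we construct a connective ring spectrum $\E_R$ whose $\pi_0$ is the Cartier ring. We show that $p$-typical curves give an equivalence from spectrum valued formal moduli problems over $R$ to $V$-complete $\E_R$-modules. For a perfect ring $k$ of characteristic $p$ we determine the spectrum $\E_k$. It is a completed Rees construction on the lower $p$-central series filtration of the sphere, and modulo $V$ its homotopy is the lambda algebra tensored with $k$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about commutative formal groups in derived algebraic geometry. We classify them by modules over a single ring spectrum, and we show that in characteristic $p$ this ring spectrum is built from the sphere.

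Cartier's theorem \cite{Ca,Zi} identifies commutative formal groups over an ordinary $\Zp$-algebra $R_0$ with certain modules over the Cartier ring $E(R_0)$. The module of a group consists of its $p$-typical curves. The theorem does not apply when the base is a derived ring, or when the group is replaced by a complex or a higher group stack. The problem of extending it goes back to Artin and Mazur \cite[Question (a)]{AM}. They asked for an object of a derived category which refines their formal groups $\Phi^r$, and noted that Cartier's theory would have to be extended or circumvented; see the account in \cite[\S1.1]{MMY}.

We work with the $\infty$-category $\F_R$ of \emph{stable formal moduli problems} over an animated $\Zp$-algebra $R$. Its objects are the functors from small $R$-algebras to spectra which satisfy Schlessinger's condition (\ref{fmp}). Over a field of characteristic zero, $\F_R$ is the derived category of that field, by the theorem of Lurie and Pridham \cite{SAG,Pr}. Our main result, Theorem \ref{main}, describes $\F_R$ in general.

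\begin{theorem*}
There is a connective ring spectrum $\E_R$ with $\pi_0\E_R=E(\pi_0R)$ such that the functor of $p$-typical curves is an equivalence from $\F_R$ to the $\infty$-category of $V$-complete $\E_R$-modules. The tangent complex corresponds to reduction modulo $V$.
\end{theorem*}

In particular we obtain a classification of formal Lie groups over animated rings (Corollary \ref{Lie}), and a Cartier theory for the derived Artin--Mazur formal group (\ref{ArtinMazur}). Over a field, formal moduli problems are equivalent to the partition Lie algebras of Brantner and Mathew \cite{BM}, so the theorem also identifies the stabilization of partition Lie algebras.

The ring spectrum $\E_R$ is usually not discrete, even when $R$ is. Let
\[ \Sph^\wedge_p=\Sph^{(0)}\longleftarrow \Sph^{(1)}\longleftarrow \Sph^{(2)}\longleftarrow\cdots \]
be the filtration of the $p$-complete sphere which comes from the lower $p$-central series of free groups. Its spectral sequence is the form of the Adams spectral sequence whose $E^1$-term is the lambda algebra $\Lambda$ \cite{6A}. Put $\Sph^{(s)}=\Sph^{(0)}$ for $s<0$. In Theorem \ref{sphere} we prove

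\begin{theorem*}
Let $k$ be a perfect $\Fp$-algebra, and let $\Sph_{W(k)}$ be the $p$-complete Moore spectrum of its Witt vectors. There is an equivalence of spectra
\[ \E_k\ \simeq\ \lim_n\ \bigoplus_{s\in\Z}\ \Sph_{W(k)}\wedge \Sph^{(s)}/\Sph^{(s+n)} \]
under which $V$ is induced by the maps $\Sph^{(s+1)}\to\Sph^{(s)}$. Moreover $\pi_*(\E_k/V)\cong k\otimes\Lambda$, and $\Sph_{W(k)}$ is a retract of $\E_k$.
\end{theorem*}

This should be compared with the classical ring $E(k)$, which is obtained in the same way from the $p$-adic filtration of $W(k)$. It follows that the $p$-primary stable stems inject into $\pi_*\E_k$, so $\E_k$ is not a differential graded ring. Complexes of ordinary Cartier modules describe all objects whose homotopy lies in $2p-3$ consecutive degrees, and this range is sharp (Corollary \ref{range}).

The closest earlier results are the following. Kothari and Mundinger \cite{KM} classify connected finite locally free commutative group schemes over an ordinary $p$-nilpotent ring by two-term complexes of Cartier modules. Mondal, Moulinos and Yang \cite{MMY} approach the question of Artin and Mazur through unipotent spectra over a field. They embed the bounded below ones into modules over the endomorphism spectrum of $\mathbb G_a$. Derived $V$-complete Cartier modules, and a topological version different from ours, occur in the work of Antieau and Nikolaus \cite{AN}. The higher extension groups of the additive group were computed by Breen \cite{Br}, and Konovalov \cite{Ko} relates $\Lambda$ to Koszul duality for simplicial restricted Lie algebras. Schwede \cite{Sch} describes formal group laws over an ordinary ring as maps of ring spectra out of $H\Z$. As in \cite{Sch}, we filter rings of formal functions and study the layers after Dold--Puppe stabilization, where diagonalizable functors vanish.

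\medskip
\noindent{\bf Prerequisites.}
We use stable $\infty$-categories as in \cite{HA}, and write $\map$ for mapping spectra. We also need the structure theory of graded Hopf algebras \cite{MM}, and the definition of the Cartier ring and its $p$-typical idempotent \cite{Zi}. The two substantial inputs from homotopy theory are recalled in (\ref{lambda}) and (\ref{lcs}). Throughout, $p$ is a fixed prime and $R$ is an animated $\Zp$-algebra. Unadorned tensor products are derived tensor products over $\Zp$, except that tensor products of $\Fp$-vector spaces are over $\Fp$. Weights never introduce signs.

\bigskip
\noindent{\bf Outline of the paper}

\medskip
\noindent{\bf Section \ref{review}.} We fix notation for the stabilization of $\Gamma$-spaces and for formal moduli problems.

\smallskip
\noindent{\bf Section \ref{free}.} We stabilize the free \emph{noncommutative} formal groups on finite sets of curves. The result is an object $P$ of $\F_R$ which corepresents curves.

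\smallskip
\noindent{\bf Section \ref{tangent}.} We compute the tangent complex of $P$ by comparison with free restricted Lie algebras.

\smallskip
\noindent{\bf Section \ref{typical}.} We split off the $p$-typical part of $P$, define $\E_R$ as its endomorphism ring, and prove the first theorem.

\smallskip
\noindent{\bf Section \ref{filtration}.} We map free groups to groups of homogeneous curves and prove the second theorem.

\smallskip
\noindent{\bf Section \ref{perspectives}.} We give the applications and mention what is left open.

\section{Review of stabilization and formal moduli problems}\label{review}

\begin{para}{\bf Stabilization.}
Let $F$ be a functor from finite pointed sets to a cocomplete stable $\infty$-category. We assume that $F$ is \emph{reduced}, that is, $F(*)=0$. Evaluating on simplicial spheres and realizing, we form
\[ F^\st=\colim_n\ \Sigma^{-n}F(S^n). \]
There is a natural map $F(1^+)\to F^\st$, where $1^+=\{*,1\}$. Stabilization commutes with colimits in $F$, and with colimit preserving functors on the target. For every object $Y$ we have
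\begin{equation}\label{powers}
(K\mapsto K^{\wedge r}\wedge Y)^\st\simeq
\begin{cases} Y& r=1,\\ 0& r\geq2,\end{cases}
\end{equation}
because the transition maps are induced by the diagonal $S^1\to S^r$.

For a $\Gamma$-space $F$, that is, a reduced functor to pointed spaces, we put $F^\st=(\Sigma^\infty F)^\st$. This is the usual connective spectrum of $F$. If $F$ takes values in connective modules, it agrees with the stabilization formed in modules. A map is a \emph{stable equivalence} if it induces an equivalence on stabilizations. A functor is \emph{diagonalizable} if it has the form $K\mapsto\bar F(K,K)$, with $\bar F$ reduced in each variable.
\end{para}

\begin{lemma}\label{stab}
\begin{enumerate}
\item[(a)] For a $\Gamma$-space $F$, the space $F(S^n)$ is $(n-1)$-connected, and $\pi_{n+i}F(S^n)\to\pi_iF^\st$ is bijective for $i\leq n-2$.
\item[(b)] An objectwise fibre sequence of $\Gamma$-spaces with connected base stabilizes to a fibre sequence. So does a short exact sequence of group valued functors.
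\item[(c)] If $F$ takes values in abelian groups, then $\pi_0F^\st$ is a quotient of $F(1^+)$. If $F$ is also diagonalizable, then $F^\st=0$.
\item[(d)] Let $f$ be a stable equivalence between functors to $\Fp$-vector spaces, and let $\Phi$ be a reduced endofunctor of $\Fp$-vector spaces. Then $\Phi f$ is a stable equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is standard; see \cite[\S4]{BF} and \cite[5.21]{Ly}. In (b), evaluation at $S^n$ gives a fibre sequence of spaces, by \cite[B.4]{BF} in the first case and because surjections of simplicial groups are fibrations in the second. Now use (a).

For (c), note that $F(S^n)$ is zero below simplicial degree $n$ and is $F(1^+)$ in degree $n$. In the diagonalizable case $F(S^n)$ is $(2n-1)$-connected, by the Eilenberg--Zilber theorem; compare \cite{DP}.

For (d), the map $f(S^n)$ is bijective on $\pi_j$ for $j\leq 2n-2$. Simplicial vector spaces are homotopy equivalent to sums of Eilenberg--MacLane objects, and maps between them are determined up to homotopy by their effect on homotopy groups. So up to simplicial homotopy, $f(S^n)$ is an isomorphism in simplicial degrees $\leq 2n-2$. Since $\Phi$ preserves simplicial homotopies, $\Phi f(S^n)$ is bijective on $\pi_j$ for $j\leq 2n-3$.
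\end{proof}

\begin{para}\label{fmp}{\bf Stable formal moduli problems.}
We consider augmented animated $R$-algebras $A$, with augmentation ideal $\m_A$. A map $A\to B$ is \emph{elementary} if it is part of a pullback square
\begin{equation}\label{square}
\begin{array}{ccc} A&\longrightarrow&R\\ \downarrow&&\downarrow\\ B&\longrightarrow&R\oplus N[n]\end{array}
\end{equation}
with $N$ a finite free $R$-module and $n\geq1$. An algebra is \emph{small} if its augmentation is a finite composite of elementary maps. We write $\Art_R$ for the $\infty$-category of small algebras.

A \emph{stable formal moduli problem} is a functor $G\colon\Art_R\to\Sp$ which satisfies $G(R)=0$ and takes the squares \eqref{square} to pullback squares. By pasting, $G$ then preserves every pullback of an elementary map. These functors form a stable $\infty$-category $\F_R$, in which limits and colimits are computed objectwise. If $R$ is a field, the small algebras are the animated local Artin algebras with residue field $R$, and $\F_R$ is the stabilization of the formal moduli problems of \cite[Def.~1.4]{BM}.

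The functor $N\mapsto G(R\oplus N)$ on finite free modules is additive. So it has the form $T(G)\otimes_RN$ for an $R$-module $T(G)$, the \emph{tangent complex}, and then $G(R\oplus N[n])=T(G)\otimes_RN[n]$. The functor $T$ preserves limits and colimits. By induction over elementary maps it detects equivalences, and $G$ takes connective values if $T(G)$ is connective.
\end{para}

\begin{para}\label{towers}{\bf Graded rings and curves.}
By a \emph{graded ring} we mean a commutative $\Zp$-algebra $O=\bigoplus_{w\geq0}O_w$ with $O_0=\Zp$ and all $O_w$ finite free. We call $w$ the \emph{weight}, and write $O_{<w}$ for the quotient by the weights $\geq w$.

The map $O_{<w+1}\to O_{<w}$ is elementary. Indeed, the bar construction for the translation action of $O_w$ on $O_{<w+1}$ is a simplicial ring which resolves $O_{<w}$. It maps onto $\Zp\oplus O_w[1]$ with fibre $O_{<w+1}$. So for $G\in\F_R$ we can define
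\[ G_w(O)=G(R\otimes O_{<w}),\qquad G(O)=\lim_wG_w(O). \]
All our towers $Y_w$ start with $Y_1=0$, and the fibre of $Y_{w+1}\to Y_w$ is called the \emph{$w$-th layer}. A map of towers which is an equivalence on layers is an equivalence. The $w$-th layer of the tower above is $T(G)\otimes O_w$, naturally for graded maps.

We let $\Spf O$ be the functor $\colim_w\Map(R\otimes O_{<w},-)$ from $\Art_R$ to pointed spaces. The Yoneda lemma gives $\map(\Sigma^\infty\Spf O,G)=G(O)$.

For $O=\Zp[t]$, with $t$ of weight one, we obtain the spectra of \emph{curves}
\[ C_w(G)=G(R[t]/t^w),\qquad C(G)=\lim_wC_w(G). \]
All layers are $T(G)$. So if $T(G)$ is $n$-connective, then the maps of the tower are surjective on $\pi_n$, and $C(G)$ is $n$-connective.
\end{para}

\begin{lemma}\label{family}
Let $K\mapsto O_K$ be a contravariant functor from finite pointed sets to graded polynomial rings, with $O_*=\Zp$. Let $\g_K$ be the graded dual of the indecomposables of $O_K$. Then
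\[ A\longmapsto \bigl(K\mapsto (\Spf O_K)(A)\bigr)^\st \]
is a stable formal moduli problem with tangent complex $R\otimes\g^\st$.
\end{lemma}

\begin{proof}
Let $O$ be a graded polynomial ring on generators $x_1,x_2,\dots$. The tower $O_{<w}$ is pro-isomorphic to the tower $\Zp[x_1,\dots,x_d]/(x_1^d,\dots,x_d^d)$. A map $R[x]/x^d\to A$ is a point $a$ of $\Omega^\infty\m_A$ together with a nullhomotopy of $a^d$, and raising $d$ multiplies the nullhomotopy by $a$. For small $A$ the class of $a$ is nilpotent, so the colimit over $d$ is $\Omega^\infty\m_A$. Hence
\begin{equation}\label{points} (\Spf O)(A)\simeq\colim_d\ (\Omega^\infty\m_A)^d. \end{equation}
In particular the natural map $\Omega^\infty(N[n]\otimes\g_K)\to(\Spf O_K)(R\oplus N[n])$ is an equivalence. The case $n=0$ identifies the tangent complex.

As a filtered colimit of corepresentable functors, $\Spf O_K$ takes a square \eqref{square} to a fibre sequence. The base is connected since $n\geq1$. So Lemma \ref{stab}\,(b) applies.
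\end{proof}

The construction $\Spf$ preserves finite products and is functorial for continuous maps of completed rings. So a classical commutative formal group law defines a functor from small algebras to connective $H\Z$-modules. The last paragraph of the proof shows that this is a stable formal moduli problem. If $R\to R'$ is a ring map, we regard $G\in\F_{R'}$ as an object of $\F_R$ by $A\mapsto G(R'\otimes_RA)$. This does not change the curves or the tangent complex.

\section{The free object on a curve}\label{free}

In Cartier's theory, curves are corepresented by the formal Witt group, the free commutative formal group on a curve. In $\F_R$ the corepresenting object is the stabilization of the noncommutative version.

\begin{construction}
For a finite pointed set $K$, let $H_K$ be the free associative $\Zp$-algebra on generators $Z_{c,i}$ of weight $i$, for $c\in K\setminus\{*\}$ and $i\geq1$. We make $H_K$ a cocommutative Hopf algebra by declaring the series
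\[ Z_c(t)=1+\sum_{i\geq1}Z_{c,i}\,t^i \]
to be group-like. With the convention $Z_*(t)=1$ it is a functor of $K$. For $w\geq1$ there is a natural decomposition into reduced free modules
\begin{equation}\label{words}
(H_K)_w=\bigoplus_{r\geq1}\ \bigoplus_{i_1+\dots+i_r=w}\ \widetilde{\Z}_{(p)}[K^{\wedge r}].
\end{equation}
Let $O_K$ be the graded dual of $H_K$, let $J_K=\Spf O_K$, and let $\g_K=\Prim H_K$. For $K=1^+$ we drop $K$ and $c$ from the notation. So $H$ is the Hopf algebra of noncommutative symmetric functions, which was used in the theory of formal groups by Ditters \cite{Di}.
\end{construction}

For $K=1^+$ the next lemma is Hazewinkel's theorem \cite{Ha}, localized at $p$. The argument through Borel's theorem is as in \cite{BR}.

\begin{lemma}\label{poly}
The graded ring $O_K$ is polynomial. In particular the formation of $\g_K$ commutes with reduction modulo $p$.
\end{lemma}

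\begin{proof}
The Frobenius of $\Fp\otimes O_K$ is dual to the algebra endomorphism of $\Fp\otimes H_K$ which sends $Z_{c,i}$ to $Z_{c,i/p}$, or to $0$ if $p\nmid i$. That endomorphism is surjective, so the Frobenius is injective. By Borel's structure theorem \cite[\S7]{MM}, the Hopf algebra $\Fp\otimes O_K$ is polynomial. So is $\mathbb Q\otimes O_K$.

In both cases the number of generators of each weight is determined by the Poincar\'e series. Hence the indecomposables of $O_K$ form a free $\Zp$-module. Lifts of a basis generate $O_K$, and they are algebraically independent by a count of ranks.
\end{proof}

By Lemmas \ref{family} and \ref{poly}, the formula
\[ P(A)=\bigl(K\mapsto J_K(A)\bigr)^\st \]
defines an object of $\F_R$ with connective tangent complex $T(P)=R\otimes\g^\st$. The series $Z(t)$ is a graded map $O\to\Zp[t]$. It gives a curve in $J$, and hence a curve in $P$. A graded Hopf algebra endomorphism $f$ of $H$ acts on every free factor of $H_K$, and hence on $P$.

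\begin{theorem}\label{corep}
For every $G\in\F_R$, evaluation on this curve is an equivalence $\map(P,G)\simeq C(G)$.

Let $f$ be a graded Hopf algebra endomorphism of $H$ with $f(Z_w)\equiv c_wZ_w$ modulo decomposables. Then the action of $f$ on $C(G)$ is the limit of a natural action on the tower $C_w(G)$, and $f$ acts on the $w$-th layer as multiplication by $c_w$.
\end{theorem}

\begin{proof}
We have $P=(K\mapsto\Sigma^\infty J_K)^\st$ in the $\infty$-category of all functors $\Art_R\to\Sp$. So $\map(P,G)$ is the stabilization of $K\mapsto G(O_K)$, regarded as a functor to $\Sp^\op$. This stabilization is a limit of spectra. Therefore
\[ \map(P,G)=\lim_wC'_w,\qquad C'_w=\bigl(K\mapsto G_w(O_K)\bigr)^\st \text{ formed in }\Sp^\op. \]
Evaluation on the curve is the limit of the maps of towers $C'_w\to G_w(O)\to C_w(G)$.

The $w$-th layer of the tower $C'$ is the stabilization of $K\mapsto T(G)\otimes(O_K)_w$. By \eqref{words} this functor is a finite product of functors $K\mapsto\map(\Sigma^\infty K^{\wedge r},T(G))$, and exactly one factor has $r=1$. By \eqref{powers}, applied in $\Sp^\op$, only that factor survives. It maps by the identity to the $w$-th layer $T(G)$ of the tower of curves. So $C'_w\to C_w(G)$ is an equivalence of towers.

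The endomorphism $f$ acts on the tower $C'$. The factor with $r=1$ is dual to the indecomposable quotient of $(H_K)_w$. So its inclusion is equivariant, with $f$ acting on it by $c_w$.
\end{proof}

\section{The tangent complex of the free object}\label{tangent}

\begin{para}\label{witt}{\bf The formal Witt group.}
The abelianization of $H$ is the Hopf algebra $\Sym=\Zp[h_1,h_2,\dots]$ of symmetric functions. Its graded dual is again polynomial, and defines the big formal Witt group $\W$. The module $\Prim\Sym$ has a basis given by the power sums $s_w$, for $w\geq1$. Let $\Psi_w$ be the coefficient of $t^w$ in $Z(t)^{-1}\,tZ'(t)$. Since $Z(t)$ is group-like, $\Psi_w$ is primitive. It maps to $s_w$, and $\Psi_w\equiv wZ_w$ modulo decomposables. In particular $\g\to\Prim\Sym$ is surjective.

For an ordinary $\Zp$-algebra $R_0$, every curve in a commutative formal group extends uniquely to a homomorphism from $\W$. The big Cartier ring is $\Cart(R_0)=\End(\W_{R_0})^\op$. It contains an element $V_p$, which acts on curves by $t\mapsto t^p$, and the idempotent
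\[ \varepsilon=\prod_{\ell\neq p}(1-\ell^{-1}V_\ell F_\ell), \]
where $\ell$ runs through the primes. These two elements commute. The $p$-typical Cartier ring is $E(R_0)=\varepsilon\Cart(R_0)\varepsilon$, and $V=\varepsilon V_p\varepsilon$.

The idempotent $\varepsilon$ is a graded endomorphism of $\Sym$. It multiplies $s_w$ by
\[ \varepsilon_w=\begin{cases}1&\text{if $w$ is a power of $p$ (including $w=1$),}\\0&\text{otherwise.}\end{cases} \]
Hence $\varepsilon(h_w)\equiv\varepsilon_wh_w$ modulo decomposables.
\end{para}

\begin{construction}\label{lift}
The map from the dual of $\Sym$ to $O$ is a map of graded polynomial rings. It is split injective on indecomposables, because $\g\to\Prim\Sym$ is surjective. So it has a graded ring retraction. Consequently the curve $\sum\varepsilon(h_w)t^w$ lifts to a group-like series $\sum\gamma_wt^w$ with $\gamma_w\in H_w$. We define a graded Hopf algebra endomorphism $e$ of $H$ by $e(Z_w)=\gamma_w$. It lifts $\varepsilon$, so $e(Z_w)\equiv\varepsilon_wZ_w$ modulo decomposables. We do not need $e$ to be idempotent. We put
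\[ \g'_K=\colim\,(\g_K\xrightarrow{e}\g_K\xrightarrow{e}\cdots). \]
\end{construction}

\begin{para}\label{lambda}{\bf The lambda algebra.}
Let $L(K)=\bigoplus_wL_w(K)$ be the free restricted Lie algebra over $\Fp$ on the elements of $K\setminus\{*\}$, placed in weight one. We use the following theorem from \cite{6A}. The spectrum $L_w^\st$ is trivial unless $w$ is a power of $p$, and $\pi_*L^\st_{p^s}$ is the part of length $s$ of the lambda algebra $\Lambda$. For $p=2$ the generators of $\Lambda$ have the degrees $0,1,2,\dots$. For odd $p$ they have the degrees $2i(p-1)$ and $2i(p-1)+2p-3$, for $i\geq0$. So $\Lambda$ vanishes in degrees $0<j<2p-3$.
\end{para}

\begin{theorem}\label{Liealg}
\begin{enumerate}
\item[(a)] The map $\pi_0\g^\st\to\Prim\Sym$ induced by abelianization is an isomorphism.
\item[(b)] The map of restricted Lie algebras $L(K)\to\Fp\otimes\g'_K$ which sends $c$ to $Z_{c,1}$ is a stable equivalence.
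\end{enumerate}
\end{theorem}

We prove this by passing to restricted enveloping algebras $u(-)$. A bar denotes the augmentation ideal.

\begin{lemma}\label{compare}
Let $\mathfrak a\to\mathfrak b$ be a map of reduced functors from finite pointed sets to positively graded restricted Lie algebras over $\Fp$. If $\bar u(\mathfrak a)\to\bar u(\mathfrak b)$ is a stable equivalence, then so is $\mathfrak a\to\mathfrak b$.
\end{lemma}

\begin{proof}
We use induction on the weight $w$. By the Poincar\'e--Birkhoff--Witt theorem, $\bar u(\mathfrak a)_w/\mathfrak a_w$ has a natural finite filtration. Its subquotients are sums of tensor products of truncated symmetric powers of the $\mathfrak a_v$ with $v<w$. Products of two or more factors are diagonalizable, hence stably trivial. On the remaining summands the map is a stable equivalence, by induction and Lemma \ref{stab}\,(d). So it is a stable equivalence on $\bar u(\mathfrak a)_w/\mathfrak a_w$, and therefore on $\mathfrak a_w$.
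\end{proof}

By \eqref{words} and \eqref{powers}, the stabilization of $K\mapsto\Fp\otimes(H_K)_w$ is $H\Fp$ for every $w\geq1$. It is generated by $Z_w$, and decomposable elements represent zero.

\begin{lemma}\label{kernel}
Put $u_K=u(\Fp\otimes\g_K)$. If $p\nmid w$, then $(u_K)_w\to\Fp\otimes(H_K)_w$ is a stable equivalence. If $w$ is a positive multiple of $p$, then $(u_K)_w$ is stably trivial.
\end{lemma}

\begin{proof}
In this proof we reduce $H_K$ and $O_K$ modulo $p$. Let $O_K^p\subset O_K$ be the subring of $p$-th powers. The Hopf algebra $u_K$ embeds in $H_K$, and its dual is $O_K\otimes_{O_K^p}\Fp$ \cite[\S\S4,6]{MM}. Since $O_K$ is polynomial, it is free over $O_K^p$. We filter $O_K$ by the ideals generated by $(O_K^p)_{\geq j}$. The associated graded object is then naturally the tensor product of $O_K^p$ with the dual of $u_K$.

The dual of $O_K^p$ is a copy $H_K^{(p)}$ of $H_K$ with weights multiplied by $p$. So the complex
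\[ 0\to\bar u_K\to\bar H_K\to\bar H_K^{(p)}\to0 \]
is exact at both ends, and its middle homology has a filtration with associated graded object $\bar u_K\otimes\bar H_K^{(p)}$. That functor is diagonalizable, so the complex stabilizes to a fibre sequence.

The second map sends $Z_{c,pi}$ to $Z_{c,i}$. It is therefore a stable equivalence in weights divisible by $p$. In the other weights its target is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Liealg}]
We start with (b). The functor $u$ commutes with filtered colimits, so $u(\Fp\otimes\g'_K)=\colim_eu_K$. By Lemma \ref{kernel}, the stabilization of $\bar u_K$ is $H\Fp$ in each weight $w$ prime to $p$ and zero in the others, and $e$ acts in weight $w$ by $\varepsilon_w$. So only weight one survives in the colimit. On the other hand $u(L(K))$ is the tensor algebra on $\widetilde{\mathbb F}_p[K]$. By \eqref{powers} its augmentation ideal also stabilizes to $H\Fp$ in weight one. The map is an isomorphism in weight one, so Lemma \ref{compare} applies.

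For (a), let $\mathfrak a_K$ be the free restricted Lie algebra on generators $y_{c,m}$ of weight $m$, for $c\in K\setminus\{*\}$ and $p\nmid m$. We map it to $\Fp\otimes\g_K$ by sending $y_{c,m}$ to the copy of $\Psi_m$ in the free factor indexed by $c$. The stabilization of $\bar u(\mathfrak a_K)$ is $H\Fp$ in each weight $m$ prime to $p$, generated by $y_m$, and zero in the other weights. Since $\Psi_m\equiv mZ_m$, Lemmas \ref{kernel} and \ref{compare} show that $\mathfrak a\to\Fp\otimes\g$ is a stable equivalence.

The summands of $\mathfrak a_K$ which involve at least two values of $m$ are diagonalizable. So by Lemma \ref{stab}\,(c), the group $\pi_0\mathfrak a^\st$ is spanned by the iterated $p$-th powers of the $y_m$. It thus has dimension at most one in each weight.

Now $\pi_0\g_w^\st$ is a finitely generated $\Zp$-module whose reduction modulo $p$ is $\pi_0\mathfrak a^\st_w$. So it is cyclic. It surjects onto $\Zp\cdot s_w$, and this surjection must be an isomorphism.
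\end{proof}

\section{The Cartier ring spectrum}\label{typical}

We put $R_0=\pi_0R$ and regard $\W_{R_0}$ as an object of $\F_R$. It is the stabilization of the functor which sends $K$ to the product of copies of $\W_{R_0}$ indexed by $K\setminus\{*\}$. So abelianization defines a map $\rho\colon P\to\W_{R_0}$.

\begin{lemma}\label{pi0}
The ring spectrum $\End(P)^\op$ is connective, and $\rho$ induces a ring isomorphism $\pi_0\End(P)^\op\cong\Cart(R_0)$. The class of $e$ is $\varepsilon$.
\end{lemma}

\begin{proof}
On tangent complexes $\rho$ is the map $R\otimes\g^\st\to R_0\otimes\Prim\Sym$. By Theorem \ref{Liealg}\,(a) its fibre is $1$-connective. By (\ref{towers}) the same is true for the fibre of
\[ \End(P)\simeq C(P)\longrightarrow C(\W_{R_0})=\Cart(R_0). \]
The target is discrete. So $\End(P)$ is connective and the map is bijective on $\pi_0$.

This bijection sends a class $a$ to the unique classical endomorphism $\bar a$ of $\W_{R_0}$ with $\bar a\rho\simeq\rho a$. By uniqueness it is multiplicative, and $\bar e=\varepsilon$.
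\end{proof}

\begin{construction}\label{ptypical}
By Theorem \ref{corep}, $e$ acts naturally on the tower $C_w(G)$, and on the $w$-th layer it acts by $\varepsilon_w\in\{0,1\}$. Let $M_w(G)$ be the limit of the sequence $\cdots\xrightarrow{e}C_w(G)\xrightarrow{e}C_w(G)$. The composite
\[ M_w(G)\longrightarrow C_w(G)\longrightarrow\colim_eC_w(G) \]
is an equivalence, because it is one on layers. So we have natural maps of towers
\[ i\colon M_w(G)\to C_w(G),\qquad q\colon C_w(G)\to M_w(G),\qquad qi\simeq\mathrm{id}. \]
The $w$-th layer of $M_w(G)$ is $T(G)$ if $w$ is a power of $p$, and zero otherwise. In the first case $i$ and $q$ are the identity on this layer.

The spectrum of \emph{$p$-typical curves} is $M(G)=\lim_wM_w(G)$. It is corepresented by the retract $P'=\colim_eP$ of $P$. We define the \emph{Cartier ring spectrum} by
\[ \E_R=\End(P')^\op, \]
so that $M(G)$ is a left $\E_R$-module.

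On $C(\W_{R_0})$ the map $e$ is the idempotent $\varepsilon$, so there $iq=\varepsilon$. By Lemma \ref{pi0}, the idempotent of $P$ which splits off $P'$ is therefore $\varepsilon$. It follows that $\E_R$ is connective and that $\pi_0\E_R=E(R_0)$. For a classical commutative formal group $G$, every curve extends over $\W$, so $M(G)$ is the usual Cartier module.

The substitution $t\mapsto t^p$ gives a map of towers $V_p\colon C_{\lceil w/p\rceil}(G)\to C_w(G)$. We put
\[ V=qV_pi\colon\ M_{\lceil w/p\rceil}(G)\longrightarrow M_w(G). \]
In the limit this is a natural endomorphism of $M(G)$, given by multiplication with the element $V\in E(R_0)$.

For an $\E_R$-module $M$ we write $M/V$ for the cofibre of $V$ on the underlying spectrum. We call $M$ \emph{$V$-complete} if the limit of $\cdots\xrightarrow{V}M\xrightarrow{V}M$ is zero.
\end{construction}

\begin{lemma}\label{modV}
For every $G\in\F_R$ the module $M(G)$ is $V$-complete, and there is a natural fibre sequence
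\[ M(G)\xrightarrow{\ V\ }M(G)\longrightarrow T(G). \]
\end{lemma}

\begin{proof}
The $w$-th layer of the tower $C_{\lceil w/p\rceil}(G)$ is $T(G)$ if $p\mid w$ and zero otherwise. In the first case $V_p$ is the identity on this layer. So $V\colon M_{\lceil w/p\rceil}(G)\to M_w(G)$ is an equivalence on the $w$-th layer for all $w\geq2$. The first layer of the source is zero and that of the target is $T(G)$. Hence for $w\geq2$ the cofibres form the constant tower $T(G)$. Passing to the limit gives the fibre sequence.

The limit of $M(G)$ along $V$ is $\lim_w\lim_nM_{\lceil w/p^n\rceil}(G)$. It vanishes because $M_1(G)=0$.
\end{proof}

\begin{theorem}\label{main}
The ring spectrum $\E_R$ is connective, with $\pi_0\E_R=E(\pi_0R)$ and $\E_R/V\simeq R\otimes(\g')^\st$. The functor $G\mapsto M(G)$ is an equivalence from $\F_R$ to the $\infty$-category of $V$-complete left $\E_R$-modules. Its inverse is $M\mapsto P'\wedge_{\E_R}M$, and $T(G)\simeq M(G)/V$.
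\end{theorem}

\begin{proof}
The first sentence follows from Construction \ref{ptypical} and Lemma \ref{modV}, since $T(P')=\colim_eT(P)=R\otimes(\g')^\st$. The rest is a Morita argument of the kind used in \cite{DG}.

The functor $P'\wedge_{\E_R}-$ is left adjoint to $M(-)$. By the naturality in Lemma \ref{modV}, $T(P')$ is the cofibre of $V\colon\E_R\to\E_R$ as a right $\E_R$-module. Since $T$ preserves colimits, every module $N$ satisfies
\[ T(P'\wedge_{\E_R}N)\simeq T(P')\wedge_{\E_R}N\simeq N/V. \]
In other words, the unit $N\to M(P'\wedge_{\E_R}N)$ is an equivalence modulo $V$. Suppose that $N$ is $V$-complete. Then the fibre of the unit is $V$-complete and $V$ acts invertibly on it, so it is zero.

By the triangle identity, $M(-)$ takes the counit $P'\wedge_{\E_R}M(G)\to G$ to an equivalence. By Lemma \ref{modV} so does $T$. Hence the counit is an equivalence.
\end{proof}

Let $\F^{\Z}_R$ be the $\infty$-category of stable formal moduli problems with values in $H\Z$-modules. Passing to $H\Z$-module objects in Theorem \ref{main}, we see that $\F_R^{\Z}$ is equivalent to the $\infty$-category of $V$-complete modules over $H\Z\wedge\E_R$.

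\section{A filtration of the sphere}\label{filtration}

\begin{para}\label{lcs}{\bf The lower $p$-central series.}
Let $F(K)$ be the free group on $K\setminus\{*\}$. Let $\Gamma_wF(K)$ be the subgroup generated by the $p^j$-th powers of commutators of length $l$, for all $j,l$ with $lp^j\geq w$. The associated graded restricted Lie algebra is $L(K)$. For $s\geq0$ we put
\[ \Sph^{(s)}=\lim_n\ (\Gamma_{p^s}F/\Gamma_{p^n}F)^\st, \]
and for $s<0$ we put $\Sph^{(s)}=\Sph^{(0)}$. By (\ref{lambda}), the quotient $\Sph^{(s)}/\Sph^{(s+1)}$ is $L^\st_{p^s}$ for $s\geq0$. It is an $H\Fp$-module with finite homotopy groups.

For $n\geq1$ the simplicial group $F(S^n)$ is a model for $\Omega S^{n+1}$, and $\lim_wF(S^n)/\Gamma_wF(S^n)$ is its $p$-completion; see \cite{Re} and \cite[IV.4, VI.5]{BK}. The stable range in Lemma \ref{stab}\,(a) does not depend on the functor. So the generator of $F(1^+)$ gives an equivalence $\Sph^\wedge_p\simeq\Sph^{(0)}$.

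Let $k$ be a nonzero perfect $\Fp$-algebra, and let $\mathcal B$ be an $\Fp$-basis of $k$ which contains $1$. The $p$-completion of $\bigoplus_{\mathcal B}\Sph$ is the Moore spectrum $\Sph_{W(k)}$. Each $\Sph^{(s)}/\Sph^{(s+n)}$ is killed by a power of $p$, so its smash product with $\Sph_{W(k)}$ is a sum of copies of it indexed by $\mathcal B$.
\end{para}

\begin{theorem}\label{sphere}
There is an equivalence of spectra
\[ \E_k\ \simeq\ \lim_n\ \bigoplus_{s\in\Z}\ \Sph_{W(k)}\wedge\Sph^{(s)}/\Sph^{(s+n)} \]
under which multiplication by $V$ is homotopic to the map induced by the maps $\Sph^{(s+1)}\to\Sph^{(s)}$. The retract indexed by $s=0$ is $\Sph_{W(k)}$, and the unit of $\E_k$ corresponds to the unit of $\Sph_{W(k)}$. Moreover $\pi_*(\E_k/V)\cong k\otimes\Lambda$.
\end{theorem}

\begin{proof}
The last statement follows from Theorem \ref{main}, Theorem \ref{Liealg}\,(b) and (\ref{lambda}). These results also show that the weight $v$ part of $k\otimes(\g')^\st$ is zero unless $v$ is a power of $p$.

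\medskip
\noindent{\bf Step 1. Homogeneous curves.}
The space $J_K(k[t]/t^w)$ is the discrete group of group-like elements $1+\sum\gamma_it^i$ in $H_K\otimes k[t]/t^w$. For $s\in\Z$, let $J^s_{K,w}$ be the subgroup in which $\gamma_i$ has weight $p^si$, and is zero if $p^si$ is not an integer.

In terms of polynomial generators of $O_K$, this subgroup consists of the maps which send a generator of weight $v$ to a multiple of $t^{v/p^s}$, or to zero if the exponent is not an integer. So $J^s_{K,w+1}\to J^s_{K,w}$ is surjective, and its kernel is the part of weight $p^sw$ of $k\otimes\g_K$. The endomorphism $e$ of $H_K$ preserves these subgroups. We put
\[ B^s_w(k)=\colim_e\ (K\mapsto J^s_{K,w})^\st. \]
By Lemma \ref{stab}\,(b), the $w$-th layer of this tower is the part of weight $p^sw$ of $k\otimes(\g')^\st$. In particular it vanishes unless $w$ is a power of $p$.

Consider the map of towers
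\[ \bigoplus_{s\in\Z}B^s_w(k)\longrightarrow C_w(P')\xrightarrow{\ q\ }M_w(P'). \]
If $w$ is not a power of $p$, then both $w$-th layers vanish. If $w$ is a power of $p$, the map on layers is the decomposition of $T(P')=k\otimes(\g')^\st$ by weight. So this is an equivalence of towers, and
\[ \E_k=M(P')\simeq\lim_n\bigoplus_sB^s_{p^n}(k). \]
The substitution $V_p$ maps $B^{s+1}_w(k)$ to $B^s_{pw}(k)$. Since $V_p$ commutes with $\varepsilon=iq$ in $\pi_0\End(P)$, we have $qV_p\simeq Vq$ on $C(P')$. So in the limit these maps induce $V$.

\medskip
\noindent{\bf Step 2. The case $k=\Fp$.}
Sending $c$ to $Z_c(t)$ defines a homomorphism $F(K)\to J^0_{K,w}$, naturally in $K$. Let $U_a$ be the group of series over $\Fp\otimes H_K$ which are congruent to $1$ modulo $t^a$. Then $[U_a,U_b]\subset U_{a+b}$ and $U_a^p\subset U_{pa}$. On leading coefficients, the group commutator and the $p$-th power are those of the algebra $\Fp\otimes H_K$.

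So $\Gamma_aF(K)$ maps to $U_a$, and on associated graded objects we obtain the map of restricted Lie algebras with $c\mapsto Z_{c,1}$. By Theorem \ref{Liealg}\,(b), the map of towers $(F/\Gamma_wF)^\st\to B^0_w(\Fp)$ is an equivalence on layers. Hence
\[ B^0_{p^n}(\Fp)\simeq\Sph^{(0)}/\Sph^{(n)}. \]
The generator of $F(1^+)$ corresponds to the curve $Z(t)$, which represents the unit of $\E_{\Fp}$.

For $s\geq0$ the composite of group homomorphisms which defines
\[ B^s_{p^n}\xrightarrow{\ V_p^s\ }B^0_{p^{s+n}}\longrightarrow B^0_{p^s} \]
is trivial. The first map identifies the nonzero layers of $B^s_{p^n}$ with the layers of $B^0$ numbered $p^s,\dots,p^{s+n-1}$. So this is a fibre sequence.

For $s<0$ the elements of $J^s_{K,w}$ are series in $t^{p^{-s}}$. So $V_p^{-s}\colon B^0_{p^{s+n}}\to B^s_{p^n}$ is an equivalence if $s+n\geq0$, and $B^s_{p^n}=0$ otherwise.

In all cases we obtain $B^s_{p^n}(\Fp)\simeq\Sph^{(s)}/\Sph^{(s+n)}$, compatibly with the maps of the tower and with $V_p$.

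\medskip
\noindent{\bf Step 3. Perfect coefficients.}
The substitutions $t\mapsto b^{p^s}t$, for $b\in\mathcal B$, define a map of towers
\[ \bigoplus_{\mathcal B}B^s_w(\Fp)\longrightarrow B^s_w(k). \]
On the layer $w=p^n$, the summand indexed by $b$ maps by multiplication with $b^{p^{s+n}}$. Since $k$ is perfect, these elements again form a basis of $k$. So the map is an equivalence. It commutes with $V_p$, because $b^{p^{s+1}}t^p=(b^{p^s}t)^p$. This proves the formula for $\E_k$.

It remains to identify $\lim_n\bigoplus_{\mathcal B}\Sph^{(0)}/\Sph^{(n)}$, which is a $p$-complete spectrum. In each degree, the mod $p$ homotopy groups of $\Sph^{(0)}/\Sph^{(n)}$ form a tower of finite groups whose limit is the finite group $\pi_*(\Sph/p)$. Such a tower is pro-isomorphic to its limit, and direct sums of copies of a pro-isomorphism are pro-isomorphisms. So the map from $\bigoplus_{\mathcal B}\Sph$ is an equivalence modulo $p$, and the limit is $\Sph_{W(k)}$.
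\end{proof}

\section{Perspectives}\label{perspectives}

We first determine how much of $\F_R$ is described by the ordinary Cartier ring. A group with an endomorphism $V$ is \emph{derived $V$-complete} if $\lim$ and $\lim^1$ along $V$ both vanish. By the Milnor sequence, an $\E_R$-module is $V$-complete if and only if its homotopy groups are derived $V$-complete. So the $V$-complete modules are closed under truncation, and Theorem \ref{main} gives

\begin{corollary}
The homotopy groups of $M(G)$ define a $t$-structure on $\F_R$. Its heart is the abelian category of derived $V$-complete modules over $E(\pi_0R)$.
\end{corollary}

Let $D(E(R_0))^\wedge$ be the $\infty$-category of $V$-complete complexes of $E(R_0)$-modules. Restriction along $\E_R\to E(R_0)$ gives functors from it to $\F_R$ and to $\F^{\Z}_R$.

\begin{corollary}\label{range}
Let $R$ be an ordinary $\Zp$-algebra.
\begin{enumerate}
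\item[(a)] We have $\pi_j\E_R=0$ for $0<j<2p-3$. The functor $D(E(R))^\wedge\to\F_R$ is an equivalence on objects with homotopy in degrees $0,\dots,2p-4$.
\item[(b)] Suppose that $R/p\neq0$. Then the unit of $\E_R$ is injective on the $p$-primary stable stems, so $\E_R$ is not an $H\Z$-algebra. Some object with homotopy in degrees $0,\dots,2p-3$ is not in the image of $D(E(R))^\wedge$.
\item[(c)] If $R/p\neq0$, then the functor $D(E(R))^\wedge\to\F_R^{\Z}$ is not an equivalence either.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Since $P'$ is a retract of $P$, each weight of $(\g')^\st$ is a retract of the corresponding weight of $\g^\st$. So its homotopy groups are finitely generated over $\Zp$, and its $\pi_0$ is free by Theorem \ref{Liealg}\,(a). Modulo $p$ the homotopy of $(\g')^\st$ is $\Lambda$. By Nakayama's lemma, $\pi_j(\g')^\st=0$ for $0<j<2p-3$. The same then holds for $\E_R/V=R\otimes(\g')^\st$.

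In these degrees $V$ is therefore surjective on the derived $V$-complete group $\pi_j\E_R$, which forces that group to vanish. The second claim follows, because modules with homotopy in degrees $0,\dots,n$ depend only on $\tau_{\leq n}\E_R$.

(b) Choose a map from $R$ to a perfect field $k$ of characteristic $p$. It induces a map from the spectrum $C(P)$ formed over $R$ to the one formed over $k$, and this map takes $\varepsilon$ to $\varepsilon$. By Theorem \ref{sphere}, a nonzero $p$-primary stable class $\alpha$ satisfies $\alpha\varepsilon\neq0$ over $k$. So the same holds over $R$.

For $\alpha$ of degree $2p-3$ we conclude that $\alpha$ acts nontrivially on $\pi_0$ of the $V$-complete module $\tau_{\leq2p-3}\E_R$. So this module does not underlie a complex.

(c) The object $H\Z\wedge P'$ corepresents $M$ on $\F_R^{\Z}$. If the functor were an equivalence, this object would be the image of $E(R)$. Its tangent complex $H\Z\wedge T(P')$ would then be the discrete module $E(R)/V$. But $HR$ is the weight one summand of $T(P')$, and $\pi_{2p-2}(H\Z\wedge HR)$ contains $R/p$.
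\end{proof}

Next we specialize to smooth groups. As in \cite[\S1.6]{Ell}, their group structures are taken to be strictly commutative. So by a \emph{formal Lie group of dimension $d$} over $R$, with free Lie algebra, we mean a functor from $\Art_R$ to connective $H\Z$-modules whose underlying pointed functor is equivalent to $\Spf\Zp[x_1,\dots,x_d]$.

\begin{corollary}\label{Lie}
For every animated $\Zp$-algebra $R$, the functor $M$ is an equivalence from these formal Lie groups to those $V$-complete $H\Z\wedge\E_R$-modules $M$ for which $M/V$ is a free $R$-module of rank $d$.
\end{corollary}

\begin{proof}
A formal Lie group $G$ lies in $\F_R^{\Z}$, by the last paragraph of the proof of Lemma \ref{family}. We have $T(G)\simeq R^d$ by \eqref{points}.

Conversely, suppose that $G\in\F^{\Z}_R$ satisfies $T(G)\simeq R^d$. Then $G$ takes connective values. The layers of the tower of curves are connective, so a basis of $T(G)$ lifts to $d$ curves. Their sum is a map $\Spf\Zp[x_1,\dots,x_d]\to\Omega^\infty G$, which is an equivalence on the algebras $R\oplus N$. On $R\oplus N[n]$ it is a map of $(n-1)$-connected spaces whose $n$-fold loop map is an equivalence, so it is an equivalence there too. Both functors take the squares \eqref{square} to pullbacks. Hence the map is an equivalence on all small algebras.
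\end{proof}

\begin{para}\label{ArtinMazur}{\bf Artin--Mazur formal groups.}
Let $X$ be a proper scheme over a field $k$ of characteristic $p$. For an affine open $U$, the functor $A\mapsto\widehat{\mathbb G}_m(\mathcal O(U)\otimes_kA)$ is an object of $\F_k$, with Cartier module $W(\mathcal O(U))$. Let $\Phi_X$ be the \v Cech complex of these objects for a finite affine cover. For an ordinary Artin algebra $A$ we have
\[ \pi_{-r}\Phi_X(A)=\ker\bigl(H^r(X_A,\mathbb G_m)\to H^r(X,\mathbb G_m)\bigr), \]
which is the Artin--Mazur functor $\Phi^r(A)$.

Since $M$ preserves limits, $M(\Phi_X)$ is the complex of $E(k)$-modules $R\Gamma(X,W\mathcal O_X)$. By Theorem \ref{main}, the object $P'\wedge_{\E_k}E(k)$ is the $p$-typical formal Witt group $\W_p$, and
\[ \Phi_X(A)\simeq\W_p(A)\otimes^L_{E(k)}R\Gamma(X,W\mathcal O_X). \]
So $\Phi_X$ refines all the $\Phi^r$ and is determined by its Cartier module, with no hypothesis of smoothness or representability. Moreover, the spectrum of maps from $\Phi_X$ to any $G\in\F_k$ is the spectrum of $\E_k$-linear maps from $R\Gamma(X,W\mathcal O_X)$ to $M(G)$.
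\end{para}

\begin{para}{\bf Further questions.}
Theorem \ref{sphere} determines the spectrum $\E_k$, its unit and the action of $V$, and Theorem \ref{main} determines the ring $\pi_0\E_k$. We have not described the full multiplicative structure in terms of the filtration $\Sph^{(s)}$. We also do not treat bases which are not $p$-local. There one has an operator $V_\ell$ for every prime $\ell$, and the completeness condition has to involve all of them.
\end{para}

\end{document}
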